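\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem*{thm1}{Theorem 1}
\newtheorem*{thm2}{Theorem 2}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{crr}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{assu}{Assumption}
\newtheorem{step}{Step}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Pd}{\mathcal P_d}
\newcommand{\Cd}{\mathcal C_d}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\I}{\mathcal I}
\newcommand{\tf}{\tilde f}
\newcommand{\ol}{\overline}
\newcommand{\Per}{\operatorname{Per}}

\title{Local connectivity in the space of polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
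From degree three on, parabolic points prevent the connectedness locus of polynomials from being locally connected. We show that, in every degree, it is locally connected at each polynomial which has no indifferent cycle and is at most finitely renormalizable. This extends to all degrees the theorem of Yoccoz on the Mandelbrot set at such parameters.
\end{abstract}

\section{Introduction and basic properties}

This article deals with the space $\Pd\simeq\C^{d-1}$ of monic centered polynomials of degree $d\ge2$ and with its connectedness locus $\Cd$, the set of those whose Julia set is connected. A set is called \emph{locally connected at a point} if this point has in it a basis of connected (not necessarily open) neighbourhoods. Our main result is

\begin{thm1}
Let $f\in\Cd$ have no indifferent cycle and be at most finitely renormalizable. Then $\Cd$ is locally connected at $f$. So is $V\cap\Cd$, for every slice $V$ containing $f$.
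\end{thm1}

The slices (Definition~\ref{d:slice}) include the algebraic sets, of any dimension, obtained by prescribing critical orbit relations and multipliers of non-repelling cycles. For infinitely renormalizable maps the method gives

\begin{thm2}
Let $f\in\Cd$ have only repelling cycles. If no other such polynomial of $\Cd$ has the same rational lamination, then $\Cd$ is locally connected at $f$.
\end{thm2}

For $d=2$, Theorem~1 is due to Yoccoz (see~\cite{Hu}). Local connectivity results, for the locus or for the boundaries of its components, are known in several other one-parameter families~\cite{Fa,Ro2,AKLS,Wa}. Roesch's description~\cite{Ro1} of the maps $z+az^2+z^3$ was a preparation for a study of this kind, later carried out in~\cite{Zh}. These works cut connected neighbourhoods out of a complex curve by means of parameter rays.

In higher dimension this tool is missing, and the conclusion can fail. Lavaurs~\cite{La} showed that $\mathcal C_3$ is not locally connected at certain polynomials with a parabolic point (see also~\cite{EY}), so indifferent cycles cannot be allowed without restriction in Theorem~1. Kozlovski and van Strien~\cite{KS} proved that the maps of Theorem~1 are rigid. Their theorem is the deep input of our proof. It says that certain neighbourhoods of $f$ are small, but not that they are connected. We know of no earlier proof of local connectivity at general maps of this class, even postcritically finite ones.

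We produce connected sets with the stretching of Branner and Hubbard, who used it to prove that $\mathcal C_3$ is connected~\cite{BH} (see~\cite{La,DP} for higher degrees). Two nearby points of $\Cd$ are joined by a short path in $\Pd$, and the path is stretched down into $\Cd$. Stretching is discontinuous and its orbits need not converge~\cite{Ta,KN}, so in section~\ref{s:stretch} we replace it by a set-valued operation. It remains to see that the resulting continuum is small. We construct in section~\ref{s:cuts} curves that cut the Julia set, and show in section~\ref{s:limits} that they survive in all limits of stretchings. The closest earlier result here is Kiwi's combinatorial continuity~\cite{Ki2}, which treats limits of polynomials all of whose critical points escape. Theorem~1 is proved in section~\ref{s:rigid}. Theorem~2 and some consequences are in section~\ref{s:global}.

\medskip
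General references are~\cite{DH1,Mi}. For $f\in\Pd$, let $K(f)$ be the filled-in Julia set, $J(f)$ the Julia set, and $\A(f)$ the union of the basins of the attracting cycles in $\C$. Let $G_f$ be the Green function and $M(f)$ its maximum over the critical points. The function $M$ is continuous and proper on $\Pd$~\cite{BH}, and $\Cd=\{M=0\}$. The B\"ottcher coordinate $B_f(z)=z+O(1/z)$ is defined on $\{G_f>M(f)\}$ and depends continuously on $f$.

The external ray $R_f(\theta)$ is the gradient line of $G_f$ coming from infinity with angle $\theta$. It may stop at a critical point of $G_f$ if $f\notin\Cd$. If $f\in\Cd$, each periodic ray lands at a repelling or parabolic periodic point. Each such point is the landing point of a finite non-zero number of rays, all periodic. The \emph{rational lamination} of $f$ records which rays of rational angle land together.

A cycle is \emph{exceptional} if it is non-repelling or if some critical orbit falls into it. There are finitely many such cycles. A point is \emph{regular} if its orbit falls into a cycle which is not exceptional. Regular points have a holomorphic continuation to nearby polynomials.

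\begin{prop}[Douady--Hubbard \cite{DH1}, see also \cite{GM}]\label{p:stable}
Let $f\in\Cd$ and assume that $R_f(\theta)$ lands at a regular point $x$. For $g\in\Pd$ close to $f$, the ray $R_g(\theta)$ lands at the continuation of $x$.
\end{prop}

\begin{prop}[Roesch--Yin \cite{RY}]\label{p:jordan}
Every bounded Fatou component of a polynomial which lies in an attracting or a parabolic basin is a Jordan domain.
\end{prop}

We also use Rickman's lemma (see~\cite{DH2}): a homeomorphism of $\C$ which agrees with a quasiconformal homeomorphism on a compact set, and is quasiconformal off this set, is quasiconformal. On the compact set the two maps have the same dilatation almost everywhere.

A \emph{small Julia set of period $p$} is the connected filled-in Julia set $L$ of a polynomial-like restriction of $f^p$ of degree at least two, such that $L,f(L),\dots,f^{p-1}(L)$ meet one another at most at repelling periodic points. The map $f$ is \emph{at most finitely renormalizable} if these periods are bounded.

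\begin{rmk}\label{r:small}
Let $f\in\Cd$. A given attracting or repelling periodic point lies in small Julia sets of only finitely many periods (compare~\cite[Theorem~8.1]{McM}). Indeed, if it is attracting, $p$ divides its period. If it is repelling, an iterate that fixes a ray landing there preserves the order of the small Julia sets around the point, and so fixes each of them.
\end{rmk}

\begin{assu}
The polynomial $f\in\Cd$ has no indifferent cycle and is at most finitely renormalizable.
\end{assu}

\begin{prop}[Kozlovski--van Strien \cite{KS}, see also \cite{CDKS}]\label{p:KS}
Under Assumption~1:
\begin{enumerate}
\item[\rm(a)] The map $f$ has a Yoccoz puzzle whose pieces shrink to points. In particular $J(f)$ is locally connected, and there is a finite union $A_0$ of repelling cycles whose iterated preimages meet every non-degenerate continuum of $J(f)$.
\item[\rm(b)] There is no invariant line field on $J(f)$.
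\item[\rm(c)] If another polynomial satisfying Assumption~1 is conjugate to $f$ by an orientation preserving homeomorphism of $\C$, it is quasiconformally conjugate to $f$.
\end{enumerate}
\end{prop}

\section{Stretching near the connectedness locus.}\label{s:stretch}

For $0<\tau\le1$, the map $s_\tau(w)=w|w|^{\tau-1}$ is $\frac1\tau$-quasiconformal and commutes with $w\mapsto w^d$.

\begin{dfn}\label{d:stretch}
Let $f,g\in\Pd$. We call $g$ a \emph{$\tau$-stretching} of $f$ if there is a $\frac1\tau$-quasiconformal homeomorphism $\phi$ of $\C$, conformal on $\A(f)$, such that
\[
\phi\circ f=g\circ\phi\quad\text{on }\C,\qquad B_g\circ\phi=s_\tau\circ B_f\quad\text{near }\infty .
\]
Denote by $\Sigma_\tau(f)$ the set of these polynomials $g$. For $X\subset\Pd$, let $\Sigma_\tau(X)=\bigcup_{f\in X}\Sigma_\tau(f)$.
\end{dfn}

The stretching of~\cite{BH} is the case where the dilatation of $\phi$ vanishes on all of $K(f)$. Leaving it free on $K(f)\setminus\A(f)$ is what makes the notion closed under limits.

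\begin{rmk}\label{r:rays}
The functional equations give $G_g\circ\phi=\tau G_f$, hence $M(g)=\tau M(f)$. They also show that $B_g\circ\phi=s_\tau\circ B_f$ on the whole of $\{G_f>M(f)\}$, and that $\phi$ maps $R_f(\theta)$ onto $R_g(\theta)$ for every $\theta$.
\end{rmk}

\begin{dfn}\label{d:slice}
A \emph{slice} is an algebraic subset $V$ of $\Pd$ such that $\Sigma_\tau(V)\subset V$ for all $\tau$. The \emph{impression} $\I(f)$ of $f\in\Cd$ is the set of limits of sequences $\tf_n\in\Sigma_{\tau_n}(f_n)$, where $f_n\to f$ and $\tau_n\in(0,1]$. By Remark~\ref{r:rays} it is contained in $\Cd$.
\end{dfn}

The space $\Pd$ is a slice, and so is the set of maps having a critical point $c$ with $f^k(c)=f^l(c)$. For $|\lambda|\le1$, the set $\Per_n(\lambda)$ of maps for which $f^n$ has a fixed point of multiplier $\lambda$ is also a slice; when $|\lambda|=1$ this uses the topological invariance of the multiplier~\cite{Na}. Finite unions and intersections of slices are slices.

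\begin{prop}\label{p:continuum}
Let $V$ be a slice and $\gamma\subset V$ a path whose ends are in $\Cd$. These ends are joined by a continuum of $V\cap\Cd$, each point of which is a limit of stretchings of points of $\gamma$.
\end{prop}

\begin{crr}\label{c:criterion}
Let $V$ be a slice and $f\in V\cap\Cd$. If $\I(f)$ contains no non-degenerate continuum, then $V\cap\Cd$ is locally connected at $f$.
\end{crr}

\begin{proof}
Otherwise there are $\varepsilon>0$ and $g_n\to f$ in $V\cap\Cd$ such that every continuum of $V\cap\Cd$ containing $f$ and $g_n$ has diameter at least $\varepsilon$. An algebraic set is locally path connected, so $f$ is joined to $g_n$ by a path $\gamma_n\subset V$ whose diameter tends to $0$. Let $\Gamma_n$ be the continuum given by Proposition~\ref{p:continuum} for $\gamma_n$. Since $\Cd$ is compact, a subsequence of $(\Gamma_n)$ has a Hausdorff limit. This limit is a continuum of diameter at least $\varepsilon$, and by a diagonal argument it lies in $\I(f)$.
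\end{proof}

\noindent\emph{Proof of Proposition~\ref{p:continuum}.} We fix $\tau$ in the first three steps.

\begin{step}
For every $f\in\Pd$, the set $\Sigma_\tau(f)$ is non-empty and path connected.
\end{step}

Consider the $f$-invariant Beltrami coefficients of modulus at most $\frac{1-\tau}{1+\tau}$ which vanish on $\A(f)$ and agree near infinity with that of $s_\tau\circ B_f$. They form a convex set. It is not empty: pull the latter coefficient back to the basin of infinity and extend it by $0$.

For $\mu$ in this set, let $\phi$ be a solution of the Beltrami equation. The map $s_\tau\circ B_f\circ\phi^{-1}$ is conformal near infinity, and there is exactly one choice of $\phi$ for which it has the form $z+O(1/z)$. It is then the B\"ottcher coordinate of the polynomial $g=\phi\circ f\circ\phi^{-1}$. Hence $g\in\Pd$ and $g\in\Sigma_\tau(f)$. Every element of $\Sigma_\tau(f)$ arises in this way, and by the Ahlfors--Bers theorem $g$ varies continuously when $\mu$ runs along a segment.

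\begin{step}
If $f_n\to f$ and $g_n\in\Sigma_\tau(f_n)$, a subsequence of $(g_n)$ converges to a point of $\Sigma_\tau(f)$.
\end{step}

The numbers $M(g_n)=\tau M(f_n)$ are bounded, so we may assume that $g_n\to g$. On a fixed neighbourhood of infinity, the conjugacies $\phi_n=B_{g_n}^{-1}\circ s_\tau\circ B_{f_n}$ converge to $B_g^{-1}\circ s_\tau\circ B_f$. As they are $\frac1\tau$-quasiconformal on $\C$, a subsequence converges to a $\frac1\tau$-quasiconformal conjugacy $\phi$ from $f$ to $g$. A compact subset of $\A(f)$ lies in $\A(f_n)$ for large $n$, so $\phi$ is conformal on $\A(f)$.

\begin{step}
If $f\in\Cd$, then $f\in\Sigma_\tau(f)$ (see~\cite{BH}).
\end{step}

The map $B_f^{-1}\circ s_\tau\circ B_f$ is defined on all of $\C\setminus K(f)$. It moves each point by the distance $\log\frac1\tau$ in the hyperbolic metric of this domain. So it extends by the identity on $K(f)$ to a homeomorphism of $\C$. By Rickman's lemma this homeomorphism satisfies Definition~\ref{d:stretch} with $g=f$.

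\begin{step}
Conclusion.
\end{step}

By Step~2 the set $\Sigma_\tau(\gamma)$ is compact. Suppose that it is the union of two disjoint non-empty compact sets $X_0$ and $X_1$. By Step~1, for each $f\in\gamma$ the set $\Sigma_\tau(f)$ lies in one of them. This splits $\gamma$ into two non-empty parts, which are closed by Step~2. That is absurd.

Thus $\Sigma_\tau(\gamma)$ is a continuum of $V$. It contains the ends of $\gamma$ by Step~3, and $M\le\tau\max_\gamma M$ on it. Any Hausdorff limit of these continua as $\tau\to0$ has the required properties.\qed

\section{Cuts of the Julia set.}\label{s:cuts}

\begin{dfn}
A \emph{cut} of $f\in\Cd$ is a Jordan curve through infinity formed by two rays of rational angle and their landing points, which either coincide or are joined by a crosscut of a component of $\A(f)$. The landing points are its \emph{vertices}. It \emph{separates} two points if they lie in different components of its complement.
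\end{dfn}

Cuts are stable only when their vertices are regular. We therefore need cuts that avoid prescribed cycles.

\begin{prop}\label{p:cuts}
Let $f$ satisfy Assumption~1 and let $\B$ be a finite set of cycles. There is a finite union $A$ of repelling cycles, none of them in $\B$, such that any two distinct points of $J(f)$ are separated by a cut whose vertices are iterated preimages of $A$.
\end{prop}

The set $K(f)$ is full and locally connected, and its interior is $\A(f)$. Recall from~\cite{DH1} that two points of $J(f)$ are joined in $K(f)$ by a \emph{regulated arc}. Such an arc meets the closure of each component $U$ of $\A(f)$ in the empty set, in one point, or in the closure of a crosscut of $U$. We call it a \emph{bridge} when the last case never occurs.

A bridge is the only arc of $K(f)$ joining its ends. At each of its interior points land two rays which separate these ends. A bridge without critical point in its interior is mapped homeomorphically by $f$ onto a bridge.

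\begin{lem}\label{l:bridges}
There is a finite family $\E$ of bridges with the following properties.
\begin{enumerate}
\item The interior of every bridge contains an arc that some iterate of $f$ maps homeomorphically onto an element of $\E$.
\item Every element of $\E$ contains iterated preimages of infinitely many cycles.
\end{enumerate}
\end{lem}

\begin{proof}
Take $A_0$ from Proposition~\ref{p:KS}. For $a\in A_0$, the set $K(f)\setminus\{a\}$ has finitely many components. Two bridges that leave $a$ in the same component share an initial segment. Hence there are finitely many germs of bridges at points of $A_0$, and $f$ permutes them. Let $f^m$ fix all of them.

As the points of $A_0$ are repelling, each germ has a short representative $e$, starting at some $a\in A_0$, which the local inverse $h_0$ of $f^m$ at $a$ maps into itself. The iterates of $h_0$ converge to $a$ uniformly on $e$. Let $\E$ be the family of these representatives.

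Every bridge has an interior point $y$ with $f^n(y)\in A_0$ for some $n$. A short subarc starting at $y$ is mapped homeomorphically by $f^n$ onto an initial segment of some $e\in\E$. This segment contains $h_0^j(e)$ for large $j$. This proves~1.

Now start from any element of $\E$ and apply~1 repeatedly. As $\E$ is finite, we reach an element $e$, starting at $a$, whose interior contains an arc mapped homeomorphically onto $e$ by an iterate of $f$. Let $h_1$ be the inverse of this homeomorphism. For each $j$, the self-map $h_1\circ h_0^j$ of the arc $e$ has a fixed point $y_j\ne a$. It is periodic under $f$, and its cycle contains $h_0^j(y_j)$. These last points differ from $a$ and tend to $a$. So $e$ meets infinitely many cycles, which proves~2.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:cuts}]
For each $e\in\E$, choose a cycle outside $\B$ with an iterated preimage in $e$. For each periodic component $U$ of $\A(f)$, choose a cycle outside $\B$ which meets $\partial U$. This is possible because the return map on the Jordan curve $\partial U$ is conjugate to an expanding Blaschke product. Let $A$ be the union of the chosen cycles and $\hat A$ the set of its iterated preimages. Then $\hat A$ meets the interior of every bridge and is dense in the boundary of every component of $\A(f)$.

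Let $x\neq x'$ be in $J(f)$. If the regulated arc joining them is a bridge, take an interior point in $\hat A$ and two rays landing there which separate $x$ from $x'$. Otherwise the arc contains a crosscut of a component $U$, with ends $u$ and $u'$. Take a point of $\hat A$ in each component of $\partial U\setminus\{u,u'\}$, a ray landing at each of these two points, and a crosscut of $U$ joining them. The resulting cut separates $u$ from $u'$. It misses the two remaining parts of the regulated arc, so it separates $x$ from $x'$.
\end{proof}

\section{Limits of stretchings.}\label{s:limits}

Let $f\in\Cd$ and $\tf\in\I(f)$. Choose $f_n\to f$ and $\tf_n\to\tf$, with conjugacies $\phi_n$ as in Definition~\ref{d:stretch}. Their dilatations need not be bounded. We only use that $\phi_n$ preserves the angles of the rays and is conformal on $\A(f_n)$. The maps $\phi_n^{-1}$ have the same properties, so \emph{$f$ and $\tf$ play symmetric roles in this section}.

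\begin{lem}\label{l:basins}
Along a subsequence, $\phi_n$ converges locally uniformly on $\A(f)$ to a conformal conjugacy $\phi\colon\A(f)\to\A(\tf)$.
\end{lem}

\begin{proof}
On any compact subset of $\A(f)$ the maps $\phi_n$ are holomorphic for large $n$, with values in the uniformly bounded sets $K(\tf_n)$. So a subsequence converges to a holomorphic map $\phi$ with $\phi\circ f=\tf\circ\phi$.

Let $a$ be an attracting periodic point of $f$ and $a_n$ its continuation. The points $a_n$ and $\phi_n(a_n)$ have the same multiplier, so $\phi(a)$ is an attracting periodic point of $\tf$. It follows that $\phi$ maps $\A(f)$ into $\A(\tf)$. In the same way, a further subsequence of $\phi_n^{-1}$ converges to a map from $\A(\tf)$ into $\A(f)$. The two limits are inverse to each other.
\end{proof}

By Proposition~\ref{p:jordan}, on each component $U$ of $\A(f)$ the map $\phi$ extends to a homeomorphism $\phi_U\colon\ol U\to\ol{\phi(U)}$.

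\begin{lem}\label{l:landing}
Assume that the rays of angles $\theta$ and $\theta'$ land at regular points, both for $f$ and for $\tf$. Then they land together for $f$ if and only if they do for $\tf$.
\end{lem}

\begin{proof}
By Proposition~\ref{p:stable}, for large $n$ the answer is the same for $f$ and $f_n$, and it is the same for $\tf$ and $\tf_n$. By Remark~\ref{r:rays} it is the same for $f_n$ and $\tf_n$.
\end{proof}

Let $\B$ be the finite set formed by the following cycles of $f$:
\begin{itemize}
\item its exceptional cycles;
\item the landing cycles of the periodic rays whose angles land, for $\tf$, on an exceptional cycle;
\item the cycles containing a point $y\in\partial U$, where $U$ is a periodic component of $\A(f)$ and $\phi_U(y)$ is on an exceptional cycle of $\tf$.
\end{itemize}
A point $x\in J(f)$ is \emph{admissible} if its orbit falls into a cycle that is not in $\B$. By Lemma~\ref{l:landing}, the angles of the rays landing at such a point land for $\tf$ at one and the same regular point, denoted $\tilde x$.

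\begin{lem}\label{l:access}
Let $U$ be a component of $\A(f)$. If $x\in\partial U$ is admissible, then $\tilde x=\phi_U(x)$.
\end{lem}

\begin{proof}
Choose $l\ge0$ and $m\ge1$ such that $f^l(x)$ and $f^l(U)$ are fixed by $f^m$. Since $x$ is regular, there is a branch $T$ of $f^{-(l+m)}\circ f^l$ which fixes $x$ and is a contraction near $x$. The point $\phi_U(x)$ is regular by the choice of $\B$, so there is an analogous contraction $\tilde T$ for $\tf$ at $\phi_U(x)$. Let $T_n$ and $\tilde T_n$ be their continuations for $f_n$ and $\tf_n$. The fixed point $x_n$ of $T_n$ is the continuation of $x$.

There is an arc in $U$ landing at $x$ of the form $\bigcup_{k\ge0}T^k(\gamma)$, where $\gamma$ joins a point $z$ to $T(z)$. To get it, take an invariant arc landing at the corresponding repelling fixed point of the Blaschke product that models $f^m$ on $f^l(U)$, and lift it by $f^l$. Perturb $\gamma$ into arcs $\gamma_n\to\gamma$ joining $z$ to $T_n(z)$, and put $\delta_{n,k}=\phi_n(T_n^k(\gamma_n))$. Then $\bigcup_k\delta_{n,k}$ is a path landing at $\phi_n(x_n)$, and for fixed $k$ the arc $\delta_{n,k}$ tends to $\phi(T^k(\gamma))$.

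Take a small disk around $\phi_U(x)$ on which $\tilde T$ contracts and $\tf^{\,l+m}$ is injective. Fix $k$ so large that $\phi(T^k(\gamma))$ lies in this disk. We have $\tf_n^{\,l+m}(\delta_{n,j+1})=\tf_n^{\,l}(\delta_{n,j})$ for all $j$. For large $n$, uniqueness of path lifting gives $\delta_{n,j+1}=\tilde T_n(\delta_{n,j})$ for all $j\ge k$. Hence $\phi_n(x_n)$ is the fixed point of $\tilde T_n$, and it tends to $\phi_U(x)$.

On the other hand, let $R_f(\theta)$ land at $x$. For large $n$ the ray $R_{f_n}(\theta)$ lands at $x_n$, so $R_{\tf_n}(\theta)$ lands at $\phi_n(x_n)$. By Proposition~\ref{p:stable} this point tends to $\tilde x$.
\end{proof}

Thus every cut of $f$ with admissible vertices has a \emph{counterpart}. It is the cut of $\tf$ formed by the rays with the same two angles and by the image under $\phi$ of the crosscut, if there is one.

\begin{crr}\label{c:separate}
Let $f$ satisfy Assumption~1. Assume that $R_f(s)$ and $R_f(s')$ land at distinct points, and that $R_{\tf}(s)$ and $R_{\tf}(s')$ land at points $y$ and $y'$. Then $y$ and $y'$ are separated by a cut of $\tf$. In particular $y\ne y'$.
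\end{crr}

\begin{proof}
If the orbit of $y$ or $y'$ falls into a cycle, add to $\B$ the cycles of $f$ at which the angles of the rays of that cycle land. Proposition~\ref{p:cuts}, applied to this larger set, gives a cut with admissible vertices which separates the landing points of $R_f(s)$ and $R_f(s')$. Its two angles separate $s$ from $s'$ on the circle, so $R_{\tf}(s)$ and $R_{\tf}(s')$ lie on different sides of the counterpart. By the choice made, $y$ and $y'$ are not vertices of the counterpart.
\end{proof}

\section{Rigidity.}\label{s:rigid}

In this section $f$ satisfies Assumption~1 and $\tf\in\I(f)$. We show first that $\tf$ satisfies Assumption~1 as well.

\begin{lem}\label{l:hyperbolic}
The map $\tf$ has no indifferent cycle. Two periodic rays land together for $\tf$ if and only if they do for $f$.
\end{lem}

\begin{proof}
Suppose that $\tf$ has a periodic parabolic component $W$. Its return map induces on the Jordan curve $\partial W$ a covering of degree at least two. So $\partial W$ contains infinitely many repelling periodic points, and a periodic ray lands at each of them. A cut of $\tf$ is disjoint from $W$, hence separates no two points of $\ol W$. By Corollary~\ref{c:separate}, the corresponding rays of $f$ all land at one point. This is impossible, since they are periodic and infinite in number.

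So $\tf$ has no parabolic cycle, and the periodic rays of both maps land at repelling points. The proof of Lemma~\ref{l:landing} applies to all of them, because a ray landing at a repelling \emph{periodic} point is stable whether or not a critical orbit falls on this point~\cite{GM}. This gives the second assertion.

The rays and the map $\phi$ now define an injection, commuting with the dynamics, from the periodic points of $f$ to the repelling or attracting periodic points of $\tf$. The map $f^n$ has $d^n$ distinct fixed points, and $\tf^{\,n}$ has no more than that. So every periodic point of $\tf$ is repelling or attracting.
\end{proof}

\begin{lem}\label{l:finite}
The map $\tf$ is at most finitely renormalizable.
\end{lem}

\begin{proof}
Let $A$ be given by Proposition~\ref{p:cuts} for the set $\B$, and let $\tilde A=\{\tilde x\mid x\in A\}$. This is a finite union of cycles of $\tf$. If the lemma fails, Remark~\ref{r:small} provides a small Julia set $L$ of $\tf$ which contains no point of $\tilde A$ and no attracting periodic point. The set $L$ is compact and invariant under an iterate. So it meets neither $\A(\tf)$ nor the iterated preimages of $\tilde A$, and it is disjoint from the counterparts of all the cuts of Proposition~\ref{p:cuts}.

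Take two distinct periodic points of $L$, and rays $R_{\tf}(s)$ and $R_{\tf}(s')$ landing at them. By Lemma~\ref{l:hyperbolic}, the rays $R_f(s)$ and $R_f(s')$ land at distinct points. One of the cuts of Proposition~\ref{p:cuts} separates these points. Its counterpart then disconnects $L$, a contradiction.
\end{proof}

\begin{lem}\label{l:conjugacy}
There is a homeomorphism $h$ of $\C$ which conjugates $f$ to $\tf$, is conformal off $J(f)$, and equals $B_{\tf}^{-1}\circ B_f$ off $K(f)$.
\end{lem}

\begin{proof}
Both Julia sets are locally connected, by Lemmas~\ref{l:hyperbolic} and~\ref{l:finite} and Proposition~\ref{p:KS}. So all rays land. Corollary~\ref{c:separate} now applies in both directions: any two rays land together for $f$ if and only if they do for $\tf$. By Carath\'eodory's theorem, $B_{\tf}^{-1}\circ B_f$ extends to a homeomorphism $h$ between the closures of the basins of infinity.

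Set $h=\phi$ on $\A(f)$. For each component $U$, the maps $h$ and $\phi_U$ agree at the admissible points of $\partial U$ by Lemma~\ref{l:access}. These points are dense, so the maps agree on $\partial U$. The diameters of the bounded Fatou components tend to $0$ for both polynomials, by local connectivity. Hence the bijection $h$ is continuous, and it is a homeomorphism.
\end{proof}

We can now prove Theorem~1, in the following form.

\begin{thm1}
Under Assumption~1 the impression $\I(f)$ is finite. Consequently $V\cap\Cd$ is locally connected at $f$, for every slice $V$ containing $f$.
\end{thm1}

\begin{proof}
Let $\tf\in\I(f)$ and let $h$ be given by Lemma~\ref{l:conjugacy}. By Proposition~\ref{p:KS}(c) there is a quasiconformal conjugacy $\psi$ from $f$ to $\tf$. The homeomorphism $h^{-1}\circ\psi$ commutes with $f$. On the circle of prime ends of the basin of infinity, it induces an orientation preserving homeomorphism commuting with $\theta\mapsto d\theta$. This is a rotation by $j/(d-1)$, and the class of $j$ modulo $d-1$ determines $h^{-1}\circ\psi$ on $J(f)$.

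Suppose that $\tf_1$ and $\tf_2$, with conjugacies $h_1,\psi_1$ and $h_2,\psi_2$, give the same class $j$. Then $h_2\circ h_1^{-1}=\psi_2\circ\psi_1^{-1}$ on $J(\tf_1)$. By Rickman's lemma, $h_2\circ h_1^{-1}$ is quasiconformal. Its dilatation is $\tf_1$-invariant and vanishes off $J(\tf_1)$, so it is zero by Proposition~\ref{p:KS}(b). Thus $h_2\circ h_1^{-1}$ is affine. Being of the form $z+O(1/z)$, it is the identity, and $\tf_1=\tf_2$.

So $\I(f)$ has at most $d-1$ elements, and Corollary~\ref{c:criterion} concludes the proof.
\end{proof}

\section{Global description.}\label{s:global}

We first remove the hypothesis on renormalization when all cycles are repelling. The Julia set may then fail to be locally connected, and we use Kiwi's model~\cite{Ki1} in its place. There is a continuous map with connected fibers from $J(f)$ onto a dendrite $D$, which semi-conjugates $f$ to a map $F$ of $D$ and has the following properties:
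\begin{itemize}
\item the eventually periodic points of $F$ are dense in every arc of $D$, and their fibers are single points;
\item the branches of $D$ at such a point correspond to the sectors between the rays landing there;
\item $F$ is injective on every arc which contains in its interior no projection of a critical point.
\end{itemize}

\begin{lem}\label{l:dendrite}
Let $f\in\Cd$ have only repelling cycles and let $\B$ be a finite set of cycles. Any two distinct eventually periodic points are separated by a cut whose vertex falls into a cycle outside $\B$.
\end{lem}

\begin{proof}
Let $I$ be the arc of $D$ joining the two points. Suppose that the eventually periodic points in its interior all fall into a finite union $A_0$ of cycles. Call bridge any homeomorphic image of a subarc of $I$ under an iterate of $F$. Every bridge then has an interior point which falls into $A_0$. The points of $A_0$ have finitely many branches in $D$. They are topologically repelling in $D$, since their fibers are repelling periodic points of $f$.

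The proof of Lemma~\ref{l:bridges} uses nothing more. It shows that the interior of $I$ contains iterated preimages of infinitely many cycles, a contradiction. So some interior point of $I$ falls into a cycle outside $\B$, and two of its rays form the cut.
\end{proof}

\begin{proof}[Proof of Theorem~2]
Let $\tf\in\I(f)$. With Lemma~\ref{l:dendrite} in place of Proposition~\ref{p:cuts}, Corollary~\ref{c:separate} holds for rational $s$ and $s'$. This is all that the proof of Lemma~\ref{l:hyperbolic} needs, so $\tf$ has no indifferent cycle. It has no attracting cycle by Lemma~\ref{l:basins}. We may therefore exchange $f$ and $\tf$ in Corollary~\ref{c:separate}, and the two maps have the same rational lamination. By hypothesis $\tf=f$, and Corollary~\ref{c:criterion} applies.
\end{proof}

\begin{crr}
The locus $\Cd$ is locally connected at every postcritically finite polynomial, and at almost every point for the bifurcation measure.
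\end{crr}

\begin{proof}
Postcritically finite polynomials satisfy Assumption~1. By Dujardin and Favre~\cite{DF}, almost every polynomial for the bifurcation measure has only repelling cycles and has all its critical orbits dense in its Julia set. Such a map has no small Julia set of period $p\ge2$, so it satisfies Assumption~1 too.
\end{proof}

The \emph{stretching ray} of $g\in\Pd$ is the path $\tau\mapsto S_\tau(g)$, $0<\tau\le1$, where $S_\tau(g)\in\Sigma_\tau(g)$ is obtained with zero dilatation on $K(g)$. It is continuous in $\tau$, starts at $g$, and accumulates on $\Cd$ as $\tau\to0$.

\begin{crr}
Let $f$ be as in Theorem~1 or Theorem~2. The stretching rays of the polynomials close enough to $f$ stay in any prescribed neighbourhood of $f$.
\end{crr}

\begin{proof}
Otherwise a Hausdorff limit of initial segments of such rays would be a non-degenerate continuum of $\I(f)$.
\end{proof}

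The last consequence needs no hypothesis on the cycles. It applies to the parabolic slices $\Per_n(e^{2\pi ip/q})$ in every degree, among which is the family $z+az^2+z^3$ of~\cite{Ro1} (up to affine conjugacy).

\begin{crr}
Every connected component of a slice meets $\Cd$ in a non-empty connected set.
\end{crr}

\begin{proof}
The component is closed and contains the stretching rays of its points, so it meets $\Cd$. It is path connected, so Proposition~\ref{p:continuum} joins any two of its points in $\Cd$ by a continuum of the slice lying in $\Cd$.
\end{proof}

\begin{rmk}
We have proved no local connectivity at polynomials with an indifferent cycle, and we do not determine at which parabolic maps Lavaurs' phenomenon occurs. For $d\ge3$ the hypothesis of Theorem~2 can fail at infinitely renormalizable maps~\cite{He}. We do not know whether $\Cd$ is locally connected at those maps.
\end{rmk}

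\end{document}
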